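\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\congest}{{\sc Congest}}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{Deterministic Distributed Exact Shortest Paths in Sublinear Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give the first deterministic algorithm with a sublinear round bound for exact single source shortest paths (SSSP) in the \congest{} model. On a network with $n$ nodes and hop-diameter $D$ it runs in $\Ot(\min\{\sqrt{nD},\ \sqrt n D^{1/4}+n^{3/5}+D\})$ rounds. It handles directed and undirected graphs with non-negative $poly(n)$ integer weights, zero included. The bound is optimal up to polylogarithmic factors when $D$ is polylogarithmic and when $D\ge n^{2/3}$. The previous best deterministic bound was the $O(n)$ of Bellman-Ford, even for undirected weighted graphs and even for directed reachability.

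The main ingredient is a deterministic substitute for random vertex sampling. We compute an approximate blocker set of size $\Ot(n/h)$ for hop bound $h$ in $\Ot(h+n/h+D)$ rounds, without building shortest path trees from all vertices. This also gives deterministic $(1+\eps)$-approximate shortest paths from $k$ sources in directed graphs in $\Ot(\sqrt{n(k+D)}/\eps^{3/2})$ rounds.
\end{abstract}

\section{Introduction}

Computing shortest paths is a basic problem in the \congest{} model (see Section~\ref{sec:model}). On a network with $n$ nodes and hop-diameter $D$, the Bellman-Ford algorithm~\cite{Bellman} solves single source shortest paths (SSSP) in $O(n)$ rounds. The known lower bound is $\tilde\Omega(\sqrt n+D)$, and it holds already for $D=\Theta(\log n)$~\cite{DHK}. Starting with Elkin~\cite{Elkin}, a series of papers obtained exact algorithms with sublinear round bounds~\cite{GL,FN,CM,CF,RHMGZ}. All of them are randomized. Following Ullman and Yannakakis~\cite{UY}, they sample $\Ot(n/h)$ vertices in order to hit shortest paths that have $h$ hops.

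The deterministic counterpart of this sample is a \emph{blocker set}~\cite{King,ARKP}. Agarwal and Ramachandran~\cite{AR18} sped up its distributed construction and asked for further improvements. The known constructions~\cite{ARKP,AR18,AR20,Agarwal} first compute the paths to be hit, starting from all $n$ vertices, and their round bounds are at least linear. This is acceptable for all pairs shortest paths (APSP), but it gives nothing for SSSP. To our knowledge no deterministic sublinear bound was known for exact SSSP, or even for directed reachability, on general networks of logarithmic diameter.

\subsection{Our Results}

Throughout, $G=(V,E)$ is a directed graph with non-negative integer weights $w(e)\le poly(n)$, and $d(u,v)$ is the distance from $u$ to $v$. An undirected edge is treated as two directed edges. The notation $\Ot$ hides factors polylogarithmic in $n$.

\medskip\noindent{\bf 1. Deterministic Exact SSSP in Sublinear Rounds.}

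\begin{theorem}\label{thm:sssp}
Exact distances from a vertex $s$, and a shortest path tree rooted at $s$, can be computed deterministically in the \congest{} model within each of the following bounds.\\
(i) $\Ot(\sqrt{nD})$ rounds.\\
(ii) $\Ot(\sqrt n\,D^{1/4}+n^{3/5}+D)$ rounds.
\end{theorem}

Forster and Nanongkai~\cite{FN} obtained these two bounds with randomization. Up to polylogarithmic factors, (i) matches the lower bound for polylogarithmic $D$, and (ii) matches it for $D\ge n^{2/3}$. Between these ranges the randomized bound of~\cite{CF,RHMGZ} remains better (Table~\ref{tab}). Directed reachability and directed BFS are special cases of the theorem.

\medskip\noindent{\bf 2. Blocker Sets in Sublinear Rounds.}
We relax the notion of a blocker set by allowing a small detour.

\begin{definition}
A set $Q\subseteq V$ is an \emph{$(h,\eps)$-blocker set} if, whenever $d(u,v)<\infty$, some path from $u$ to $v$ of weight at most $(1+\eps)d(u,v)$ can be cut at vertices of $Q$ into pieces of at most $h$ hops each. (Paths in this paper may repeat vertices.)
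\end{definition}

\begin{theorem}\label{thm:blocker}
For $h\ge1$ and $0<\eps\le1$, an $(h,\eps)$-blocker set of size $\Ot(n/(\eps^2h))$ can be computed deterministically in $\Ot(h+n/(\eps^2h)+D)$ rounds.
\end{theorem}

The construction first arranges the vertices, with few repetitions, in an order that every short path follows unless it passes near one of a few centers. It then halves the vertex set repeatedly, searching only within small windows of this order.

The main difficulty is to find the order. This requires balanced directed cuts, which parallel algorithms normally obtain from random pivots. We instead run a binary search over the vertex IDs, guided by the duals of transshipment problems. The search either exposes a balanced cut or ends at a vertex that is close to half of the vertices in both directions (Lemma~\ref{lem:split}).

\medskip\noindent{\bf 3. Approximate Shortest Paths from $k$ Sources ($k$-SSP).}
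One blocker set serves all sources at once.

\begin{theorem}\label{thm:kssp}
For $k\le n$ and $0<\eps\le1$, $(1+\eps)$-approximate distances from $k$ sources can be computed deterministically in $\Ot(\sqrt{n(k+D)}/\eps^{3/2})$ rounds.
\end{theorem}

\noindent{\bf Roadmap.} Section~\ref{sec:sssp} derives Theorems~\ref{thm:sssp}(i) and~\ref{thm:kssp} from Theorem~\ref{thm:blocker}. Section~\ref{sec:blocker} constructs the blocker set from an ordered cover, and Section~\ref{sec:cover} constructs the cover. Section~\ref{sec:large} proves Theorem~\ref{thm:sssp}(ii), and Section~\ref{sec:concl} lists open problems.

\begin{table}[t]
\centering\small
\caption{Exact weighted SSSP in the \congest{} model.}\label{tab}
\renewcommand{\arraystretch}{1.25}
\setlength{\tabcolsep}{.35em}
\begin{tabular}{|l|c|c|c|l|}
\hline
Author & Weights & Directed & Deterministic & Rounds\\ \hline
Bellman-Ford~\cite{Bellman} & Arbitrary & Yes & Yes & $O(n)$\\ \hline
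Elkin~\cite{Elkin} & Arbitrary & No & No & $\Ot(n^{5/6}+n^{2/3}D^{1/3})$\\ \hline
Ghaffari, Li~\cite{GL} & Integer & Yes & No & $\Ot(n^{3/4}D^{1/4})$\\ \hline
Forster, Nanongkai~\cite{FN} & Integer & Yes & No & as in the last row\\ \hline
Chechik, Mukhtar~\cite{CM} & Integer & Yes & No & $\Ot(\sqrt nD^{1/4}+D)$\\ \hline
\cite{CF,RHMGZ} & Integer & Yes & No & $\Ot(\sqrt n+n^{2/5+o(1)}D^{2/5}+D)$\\ \hline
{\bf This paper} & Integer & Yes & {\bf Yes} & $\Ot(\sqrt{nD})$ and\\
 & & & & $\Ot(\sqrt nD^{1/4}+n^{3/5}+D)$\\ \hline
\end{tabular}
\end{table}

\subsection{Congest Model}\label{sec:model}

The network is a connected undirected graph on $V$ with hop-diameter $D$. Every edge of $G$ lies on a link and is known, with its weight, to both endpoints. The network may have other links as well. Nodes have distinct IDs of $\beta=O(\log n)$ bits. In one synchronous round a node sends a word of $O(\log n)$ bits to each neighbor; in our algorithms it sends the same word to all of them. Local computation is free, as usual. We make use of this in Lemma~\ref{lem:derand}, where it takes quasi-polynomial time.

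After $\Ot(D)$ rounds the nodes have a BFS tree of the network and know $n$, $\beta$, the largest weight, and $D$ up to a factor of two. On this tree they can broadcast $k$ words, or compute and announce $k$ sums or minima, in $O(k+D)$ rounds~\cite{Peleg}. We assume that $n$ exceeds a suitable constant, that $1/\eps$ is an integer, and that all numerical parameters, including $1/\eps$, are at most $poly(n)$.

\subsection{Related Work}

\noindent{\bf Deterministic shortest paths.} In undirected graphs, $(1+\eps)$-approximate SSSP has near-optimal deterministic algorithms~\cite{HKN,BKKL}. The known reductions from exact to approximate distances~\cite{KS,RHMGZ} create directed instances, so those algorithms do not yield exact distances.

\smallskip\noindent{\bf Many sources.} Blocker sets were used for deterministic APSP in $\Ot(n^{3/2})$ and then $\Ot(n^{4/3})$ rounds~\cite{ARKP,AR20}, and randomized APSP takes $\Ot(n)$ rounds~\cite{BN}. Agarwal~\cite{Agarwal} builds successive blocker sets in $\Ot(n)$ rounds. Exact $k$-SSP needs $\tilde\Omega(\sqrt{nk})$ rounds when $D=\Theta(\log n)$~\cite{MR}.

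\smallskip\noindent{\bf Techniques we build on.} Our ordered cover is a variant of the path covers of Haeupler, Jiang and Saranurak~\cite{HJS} and the padded decompositions of Li~\cite{Li}. Both are sequential constructions, and we take from them the idea of recursing on two overlapping sides of a cut. Confining searches to intervals of an approximate topological order is an idea from~\cite{BGW}. Transshipment was used for undirected distributed SSSP in~\cite{BKKL}. Our transshipment solver is Nemirovski's mirror prox~\cite{Nem} with Sherman's area-convex regularizer~\cite{Sherman}, analyzed in the style of~\cite{CST}; see~\cite{AJJST} for a related use in streaming. Lemmas~\ref{lem:pipe}, \ref{lem:hop}, \ref{lem:exact} and~\ref{lem:derand} are known in substance, and we prove them in the forms we need.

\section{SSSP Algorithm Using an Approximate Blocker Set}\label{sec:sssp}

We allow a \emph{source} $x$ to be given by initial values $a_x(u)\in\mathbb Z_{\ge0}\cup\{\infty\}$, each known at its vertex $u$. We set $d(x,v)=\min_u (a_x(u)+d(u,v))$, and define $d_h(x,v)$ in the same way using paths of at most $h$ hops. An ordinary source has value $0$ at one vertex and $\infty$ elsewhere. Algorithm~\ref{alg:main} is the usual skeleton method~\cite{UY,Nan,FN}, with Theorem~\ref{thm:blocker} in place of sampling.

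\begin{algorithm}[H]
\caption{Overall approximate $k$-SSP algorithm}\label{alg:main}
Input: a set $X$ of $k$ sources, hop bound $h$, accuracy $\eps$
\begin{algorithmic}[1]
\State Compute an $(h,\eps/3)$-blocker set $Q$ (Section~\ref{sec:blocker}).
\State For each $x\in X\cup Q$, compute at each $v$ an estimate with $d(x,v)\le\tilde d(x,v)\le(1+\eps/3)d_h(x,v)$ (Section~\ref{sec:hop}).
\State Let $G_Q$ be the graph on $Q$ with weights $\tilde d(c,c')$. For each $x\in X$, compute and announce the distances $\sigma(x,c)$ in $G_Q$ from the initial values $\tilde d(x,\cdot)$.
\State {\bf Local step at $v$:} for each $x\in X$ output $\min\{\tilde d(x,v),\ \min_{c\in Q}(\sigma(x,c)+\tilde d(c,v))\}$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:main}
Algorithm~\ref{alg:main} outputs at each $v$ a value in $[d(x,v),(1+\eps)d(x,v)]$ for each $x\in X$. It takes $\Ot\big(h/\eps+(1+n/(\eps^2h))(k+D)\big)$ rounds.
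\end{lemma}
\begin{proof}
No estimate is below the true distance, so neither is the output. For the upper bound, take the path provided by the blocker set and apply Step~2 to each piece. The total factor is $(1+\eps/3)^2\le1+\eps$.

Steps 1 and 2 are within the bound by Theorem~\ref{thm:blocker} and Lemma~\ref{lem:hop}. In Step~3 we run Dijkstra's algorithm for all sources together, with $c\in Q$ holding its own tentative distances. In each of $|Q|$ iterations, $k$ global minima announce the next settled vertex $c$ and its distance for every source. Each $c'\in Q$ then relaxes the edge $(c,c')$, whose weight it knows. This takes $O(|Q|(k+D))$ rounds.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:kssp} and~\ref{thm:sssp}(i)]
Setting $h=\lceil\sqrt{n(k+D)/\eps}\,\rceil$ in Lemma~\ref{lem:main} gives Theorem~\ref{thm:kssp}. The case $k=1$ and Lemma~\ref{lem:exact} give Theorem~\ref{thm:sssp}(i).
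\end{proof}

\subsection{Computing Hop-Bounded Distances}\label{sec:hop}

We reserve the word \emph{length} for positive integer edge values $\ell(e)$, and write $d_\ell$ for the resulting distances. An edge $(u,v)$ is \emph{tight} for $x$ if $d_\ell(x,v)=d_\ell(x,u)+\ell(u,v)$. The next lemma is the pipelined search of~\cite{LP,PR}.

\begin{lemma}\label{lem:pipe}
Given at most $k$ sources, in $O(k+\Delta)$ rounds each $v$ can learn all distances $d_\ell(x,v)$ that are at most $\Delta$. For these sources it also learns distinct times $t(x,v)\le k+\Delta$ such that $t(x,u)<t(x,v)$ whenever $(u,v)$ is tight for $x$.
\end{lemma}
\begin{proof}
Each vertex keeps its best estimate for each source, sorted by estimate and then by source name. In round $i\ge1$ it sends the entry, if any, whose estimate plus position equals $i$. There is at most one such entry.

Let $t(x,v)$ be $d_\ell(x,v)$ plus the position of $x$ in the sorted list of true distances at $v$. If $(u,v)$ is tight for $x$, every source that precedes $x$ at $u$ also precedes it at $v$. Since $\ell(u,v)\ge1$, we get $t(x,u)<t(x,v)$.

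We show by induction on $t(x,v)$ that $v$ sends the exact value for $x$ in round $t(x,v)$. It has this value by then, either initially or through a tight edge. The sources preceding $x$ have smaller times, so their entries are exact too. No other entry is too small, so $x$ is in its true position and is sent.
\end{proof}

\begin{lemma}[Weight rounding~\cite{KS,Nan}]\label{lem:hop}
Given $k$ sources, in $\Ot(k+h/\eps)$ rounds each $v$ can compute values $\tilde d(x,v)\in\mathbb Z\cup\{\infty\}$ with $d(x,v)\le\tilde d(x,v)\le(1+\eps)d_h(x,v)$.
\end{lemma}
\begin{proof}
For $B=1,2,4,\dots,poly(n)$, put $\delta=\eps B/(2h+2)$ and replace each weight and initial value $a$ by $\lfloor a/\delta\rfloor+1$. Apply Lemma~\ref{lem:pipe} with $\Delta=(h+1)(2/\eps+1)$. Let $\tilde d(x,v)$ be the least value of $\lfloor\delta\, d_\ell(x,v)\rfloor$ found. It is at least $d(x,v)$. For the least $B\ge\max\{1,d_h(x,v)\}$ we have $d_\ell(x,v)\le d_h(x,v)/\delta+h+1\le\Delta$. Hence $\tilde d(x,v)\le d_h(x,v)+\lfloor\eps B/2\rfloor\le(1+\eps)d_h(x,v)$.
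\end{proof}

\subsection{From Approximate to Exact Distances}

\begin{lemma}[\cite{KS,RHMGZ}]\label{lem:exact}
Exact SSSP reduces deterministically to $O(\log^2n)$ calls for $(1+\eps)$-approximate distances from one source, where $\eps=\Theta(1/\log n)$. Each call is on a subgraph of $G$ with new non-negative $poly(n)$ integer weights, and needs $O(1)$ extra rounds.
\end{lemma}
\begin{proof}
One call finds the vertices reachable from $s$, and we remove the others from $G$. Replace $w$ by $nw+1$. The old distances can be recovered by dividing by $n$ and rounding down. As the new weights are positive, choosing one tight incoming edge per vertex will give a shortest path tree. Let $\Lambda=poly(n)$ bound the distances, choose $J=O(\log n)$ with $2^J>J\Lambda$, and put $\eps=1/(8J)$.

We compute integer functions $\psi_0,\dots,\psi_J$ with $\psi_j(s)=0$ such that, for all $u$ and $v$,
\begin{equation}\label{eq:smooth}
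\psi_j(v)\ge J\,d(s,v),\qquad \psi_j(v)-\psi_j(u)<(J+j)\,d(u,v)+2^{J-j}.
\end{equation}
Given these, $p=\lceil\psi_J/(2J)\rceil$ satisfies $p(v)-p(u)\le w(u,v)$ on every edge, and $p(v)\ge d(s,v)/2$. So the weights $w(u,v)+p(u)-p(v)$ are non-negative, and under them the distance to $v$ is $d(s,v)-p(v)\le d(s,v)/2$. After $O(\log n)$ repetitions all distances are zero, and the sum of the functions $p$ is the answer.

Start with $\psi_0(v)=2^J-1$ for $v\ne s$. Given $\psi_j$, put $\alpha=J+j+1$, $\tau=2^{J-j}$, and $\psi^*(v)=\min_u(\psi_j(u)+\alpha d(u,v))$. Then $J\,d(s,v)\le\psi^*(v)\le\psi_j(v)$ and $\psi^*(v)-\psi^*(u)\le\alpha d(u,v)$. It therefore suffices to find an integer function $\psi_{j+1}\le\psi_j$ with $\psi^*\le\psi_{j+1}<\psi^*+\tau/2$.

Let $u$ attain the minimum for $v$, and let $z$ lie on a shortest path from $u$ to $v$. By the choice of $u$ and by~\eqref{eq:smooth},
\[\alpha\, d(u,z)\le\psi_j(z)-\psi_j(u)<(\alpha-1)\,d(u,z)+\tau .\]
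So $d(u,z)<\tau$, and $\psi_j(z)\in[\psi_j(u),\psi_j(u)+\alpha\tau)$.

Partition the integers into intervals of size $2\alpha\tau$ in two ways, shifted by $\alpha\tau$, and make one call for each partition. Keep the edges whose endpoints have their $\psi_j$-values in the same interval, with weights $\alpha w$. The initial value of a vertex is its $\psi_j$-value minus the left end of its interval, and we add the left end back to the result. All results are at least $\psi^*(v)$. In one of the two calls the whole path from $u$ to $v$ is kept, and the result is less than $\psi^*(v)+\eps\cdot2\alpha\tau\le\psi^*(v)+\tau/2$. Let $\psi_{j+1}(v)$ be the minimum of $\psi_j(v)$ and the two results, rounded down.
\end{proof}

\section{Computing a Blocker Set}\label{sec:blocker}

Theorem~\ref{thm:blocker} follows from a statement about a single distance scale, which we prove in Section~\ref{sec:halve}. Here $\kappa=O(\log^4n)$ is an integer fixed in Section~\ref{sec:cover}; it depends only on $n$ and $\beta$.

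\begin{lemma}\label{lem:scale}
Given lengths $\ell$ and integers $h,\Delta$ with $1\le h\le\min\{n,\Delta\}$, in $\Ot(\Delta+n/h+D)$ rounds we can compute a set $Q$ of size $\Ot(n/h)$ with the following property. If $d_\ell(u,v)\le\Delta$ and every $\ell$-shortest path from $u$ to $v$ has at least $h$ hops, then some $c\in Q$ satisfies
\[d_\ell(u,c)+d_\ell(c,v)\le d_\ell(u,v)+\kappa\Delta .\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:blocker}]
If $h\ge n$, take $Q=\emptyset$. Otherwise put
\[\gamma=\frac{\eps}{12\lceil\log_2n\rceil},\qquad h_0=\Big\lfloor\frac{\gamma^2h}{22\kappa}\Big\rfloor,\qquad \Delta=\frac{2h_0}{\gamma},\qquad g=\kappa\Delta .\]
If $h_0=0$, then $Q=V$ meets the size bound. Otherwise, for $B=1,2,4,\dots,poly(n)$, put $\delta=\gamma B/g$ and apply Lemma~\ref{lem:scale} with $h_0$, $\Delta$ and $\ell(e)=\lfloor w(e)/\delta\rfloor+1$. Let $Q$ be the union of the results. Its size and the number of rounds are as claimed.

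\emph{Claim.} Every path $P$ with $2g$ hops has a replacement $P'$ with the same ends and $w(P')\le(1+6\gamma)w(P)$, such that either (a) $P'$ has at most $g$ hops, or (b) $P'$ visits $Q$ and has at most $2g/\gamma$ hops.

Take the least $B\ge\max\{1,w(P)\}$, so that $\ell(P)\le w(P)/\delta+2g\le2g/\gamma$. Let $P_1$ be an $\ell$-shortest path between the ends of $P$ with the fewest hops. If it has at most $g$ hops, let $P'=P_1$. Otherwise, divide its first $g$ hops into $g/h_0$ subpaths of $h_0$ hops. One of them has length at most $\Delta$, and by the choice of $P_1$, Lemma~\ref{lem:scale} applies to its ends. Reroute this subpath through $Q$ to get $P'$; this adds at most $g$ to the length. In both cases $\ell(P')\le w(P)/\delta+3g\le2g/\gamma$, which also bounds the number of hops. Finally $w(P')\le\delta\,\ell(P')\le w(P)+3\gamma B$. If $w(P)\ge1$ then $B<2w(P)$. If $w(P)=0$ then $w(P')<1$, so $w(P')=0$. This proves the claim.

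Now take a simple shortest path from $u$ to $v$, and repeat the following $\lceil\log_2n\rceil$ times. Cut the path into pieces at all its visits to $Q$. Divide each piece into segments of $2g$ hops and a shorter remainder, and replace each segment as in the claim. The final weight is at most $e^{\eps/2}d(u,v)\le(1+\eps)d(u,v)$.

Suppose all pieces have at most $m$ hops before a repetition. A new piece arises from a single old piece. It has at most $m/2$ hops from replacements of type (a), and fewer than $2g$ from the remainder. It also has hops from at most two replacements of type (b), one at each end. So it has at most $m/2+5g/\gamma$ hops. At the end every piece has at most $1+10g/\gamma\le22\kappa h_0/\gamma^2\le h$ hops.
\end{proof}

\subsection{Fixing Random Choices}

We use the method of conditional expectations on the BFS tree, as in~\cite{CPS}. Let $M\le poly(n)$ be a power of two, and let $r$ be polylogarithmic. Polynomials of degree less than $r$ over a binary field give an $r$-wise independent random function $f$ from $O(\log n)$-bit names to $\{1,\dots,M\}$. Its values are uniform and its seed has $O(r\log n)$ bits.

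\begin{lemma}\label{lem:derand}
Suppose each node $v$ can evaluate a cost $F_v(f)\in[0,poly(n)]$ for every such $f$, and let $F=\sum_vF_v$. In $\Ot(D)$ rounds the nodes can agree on an $f$ with $F(f)\le\mathbb E[F]+1/2$.
\end{lemma}
\begin{proof}
Fix the seed one bit at a time. For each value of the next bit, every node computes its conditional expected cost to within $n^{-3}$. Two global sums are formed, and the value with the smaller sum is chosen. The conditional expectation of $F$ grows by at most $2n^{-2}$ per bit.
\end{proof}

\subsection{Halving Along an Ordered Cover}\label{sec:halve}

\begin{definition}[{\bf Ordered Cover}]
An \emph{ordered cover} at scale $\Delta$ is a sequence $U_1,\dots,U_t$ of subsets of $V$, together with a set $C$ of \emph{centers}, such that every path $v_0,\dots,v_m$ of length at most $\Delta$ satisfies one of the following.\\
(i) Some $v_j$ and some $c\in C$ have $d_\ell(v_j,c)+d_\ell(c,v_j)\le\kappa\Delta$.\\
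(ii) There are indices $i_0\le i_1\le\dots\le i_m$ with $v_j\in U_{i_j}$ for all $j$.
\end{definition}

\begin{lemma}\label{lem:cover}
For $1\le h\le n$, an ordered cover at scale $\Delta$ can be computed in $\Ot(\Delta+n/h+D)$ rounds, with $|U_i|\le h$ for all $i$ and with $t,|C|=\Ot(n/h)$. Each vertex lies in at most $\mu=O(\log^3n)$ sets, and knows their indices and $t$.
\end{lemma}

We prove Lemma~\ref{lem:cover} in Section~\ref{sec:cover}. Given the cover, let $\hat G$ have a vertex $(v,i)$ for each $v\in U_i$. It has an edge of length $\ell(u,v)$ from $(u,i)$ to $(v,j)$ whenever $(u,v)\in E$ and $i\le j$. Thus $\hat G$ has at most $\hat n=\mu n$ vertices. Once neighbors have exchanged their indices, a round in $\hat G$ can be simulated in $O(\mu)$ rounds.

Among the shortest paths between two vertices of $\hat G$, call \emph{canonical} the one whose vertex sequence, read backwards, is lexicographically least. Its last edge is the tight edge with the least tail. Every subpath of a canonical path is canonical, since otherwise exchanging that subpath would give a smaller sequence.

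Algorithm~\ref{alg:halve} maintains a set $S$ of \emph{terminals} in $\hat G$. Its parameters are
\[\eta=\frac1{12\lceil\log_2\hat n\rceil},\qquad K=\big\lceil2\eta^{-2}\ln(2\hat n^3)\big\rceil,\qquad \rho=\Big\lceil\frac{4K\hat n}{\eta h}\Big\rceil=\Ot(n/h).\]
A \emph{window} is the subgraph of $\hat G$ induced by an interval of indices. A path with both ends in a window stays inside it. A \emph{group} is the set of terminals on a canonical path that lies in one of the current windows, has length at most $\Delta$, begins and ends at terminals, and contains exactly $K$ terminals.

\begin{algorithm}[H]
\caption{Blocker set at one scale}\label{alg:halve}
\begin{algorithmic}[1]
\State Compute an ordered cover, and let $S$ be the set of all vertices of $\hat G$.
\While{$|S|>\rho$}
\State Scan the indices in order, closing a window as soon as it has at least $\rho$ terminals. Any remaining indices form the last window.
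\State Make each group known to the last vertex of its path.
\State Replace $S$ by a subset $S'$ with $|S'|\le(1+\eta)|S|/2$ that contains at least $(1-\eta)K/2$ terminals of every group.
\EndWhile
\State Output $Q=C\cup\{v:(v,i)\in S\text{ for some }i\}$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
\emph{Implementation.} Step 3 needs $t$ global sums. It produces at most $|S|/\rho+1\le2|S|/\rho$ windows, each with at most $\rho+h$ terminals.

For Step 4, run Lemma~\ref{lem:pipe} in all windows simultaneously, with the terminals of each window as its sources. Then make a second pass, slowed down by a factor $O(K)$. At time $t(a,b)$, vertex $b$ sends $a$, its distance from $a$, and the list of terminals on the canonical path from $a$ to $b$. If there are more than $K$ terminals, it sends a flag in place of the list. It can form this message because it has already heard from all its tight predecessors. This step takes $\Ot(\rho+h+\Delta)$ rounds.

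For Step 5, let $S'=\{a\in S:f(a)=1\}$, where $f$ is $K$-wise independent with $M=2$. A group is \emph{bad} if it keeps fewer than $(1-\eta)K/2$ terminals. The choices within a group are fully independent, so by Hoeffding's inequality it is bad with probability at most $e^{-\eta^2K/2}\le1/(2\hat n^3)$. There are at most $\hat n^2$ groups. Let $F$ be $|S'|$ plus $\hat n$ times the number of bad groups. This is a sum of locally known costs, and $\mathbb E[F]\le|S|/2+1/2$. Lemma~\ref{lem:derand} gives $F\le|S|/2+1<\hat n$. So no group is bad, and $|S'|\le(1+\eta)|S|/2$ because $|S|>\rho\ge2/\eta$.

There are at most $2\lceil\log_2\hat n\rceil=1/(6\eta)$ iterations. The bounds on the rounds and on $|Q|$ follow.

\emph{Correctness.} Let $u,v$ be as in the lemma, and consider an $\ell$-shortest path from $u$ to $v$. If it satisfies (i), the center $c$ has the required property. Otherwise it lifts to a path in $\hat G$. Let $P$ be the canonical path between the ends of this lift. It has length $d_\ell(u,v)$ and projects to a shortest path in $G$, so it has at least $h$ hops. It suffices to show that $P$ retains a terminal.

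Let $m$ be the current number of terminals on $P$. Initially $m/|S|\ge h/\hat n$. Consider an iteration that starts with $m/|S|\ge h/(2\hat n)$. The path $P$ meets each window in a subpath. Divide the terminals of each such subpath into runs of $K$ consecutive terminals, with fewer than $K$ left over. Every run is a group. The total number left over is at most
\[2K|S|/\rho\le\eta h|S|/(2\hat n)\le\eta m .\]
So at least $(1-\eta)^2m/2>0$ terminals of $P$ survive, and $m/|S|$ is multiplied by at least $(1-\eta)^2/(1+\eta)\ge1-3\eta$. Since $(1-3\eta)^{1/(6\eta)}\ge1/2$, induction gives $m/|S|\ge h/(2\hat n)$ and $m>0$ throughout.
\end{proof}

\section{Computing an Ordered Cover}\label{sec:cover}

Fix the parameters
\[\eps_0=\frac1{12\beta},\qquad L=\Big\lceil\frac{2\ln n}{\eps_0}\Big\rceil,\qquad r=\lceil\log_2n\rceil+2,\qquad\mu=1+Lr .\]
Let $M$ be the power of two in $[2\mu,4\mu)$, and put $\kappa=4M/\eps_0$ and $H=\kappa\Delta/2$.

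\begin{definition}[{\bf Potential}]
A \emph{potential} on $U\subseteq V$ is a function $\phi:U\to[0,1]$ with $\phi(v)-\phi(u)\le\ell(u,v)/H$ for every edge $(u,v)$ of $G[U]$. We write $\phi(A)$ for the average of $\phi$ over a nonempty set $A\subseteq U$. The \emph{spread} of $\phi$ is the average over $U$ of $\max\{0,\phi-\phi(U)\}$. It equals the average of $\max\{0,\phi(U)-\phi\}$.
\end{definition}

The next lemma is the key step. We prove it in Section~\ref{sec:split}.

\begin{lemma}\label{lem:split}
Given a nonempty set $U$, we can deterministically find one of the following.\\
(a) A potential on $U$ with spread at least $\eps_0$.\\
(b) A vertex $c$ and a set $U^*\subseteq U$ with $|U^*|\ge|U|/2$, such that $d_\ell(c,v)<H$ and $d_\ell(v,c)<H$ for all $v\in U^*$.\\
This takes $\Ot(H)$ rounds of communication between neighbors in $G[U]$ and $O(\log n)$ global sums, on a schedule that does not depend on $U$.
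\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Start with the one-term sequence $(V)$, and run $L$ stages. In a stage, apply Lemma~\ref{lem:split} to every set $U$ in the sequence that has more than $h$ vertices. In case (b), add $c$ to $C$, \emph{mark} the vertices of $U^*$, and replace $U$ by $U\setminus U^*$. In case (a), put $\theta_j=\phi(U)+j\Delta/H$. Choose $j\in\{1,\dots,M\}$ as described below, and replace $U$ by the two consecutive sets
\[U'=\{v\in U:\phi(v)>\theta_{j-1}\},\qquad U''=\{v\in U:\phi(v)\le\theta_j\},\]
in this order.

\emph{Paths.} A path through a marked vertex satisfies (i), since $2H=\kappa\Delta$. Consider a path of length at most $\Delta$ none of whose vertices is ever marked. It satisfies (ii) initially, and we show that each replacement preserves (ii). This is clear in case (b). In case (a), the vertices assigned to $U$ form a subpath in $G[U]$. Assign to $U'$ those that come before its first vertex with $\phi\le\theta_{j-1}$. From that vertex on, $\phi$ rises by at most $\Delta/H$, so the rest can be assigned to $U''$.

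\emph{Sizes.} In case (a), recall that $\phi$ takes values in $[0,1]$ and has spread at least $\eps_0$. So at least an $\eps_0$ fraction of $U$ has $\phi<\phi(U)=\theta_0$, and these vertices are not in $U'$. Also, at least an $\eps_0/2$ fraction has $\phi>\phi(U)+\eps_0/2=\theta_M$, and these are not in $U''$. In both cases, then, every new set has at most $(1-\eps_0/2)|U|$ vertices. After $L$ stages no set has more than $h$.

\emph{Overlap.} We make sure that a stage raises the number of sets containing any vertex by less than $r$, so this number never exceeds $\mu$. For the set with index $i$ choose $j=f(i)$, where $f$ is $r$-wise independent. A vertex of $U$ lies in both $U'$ and $U''$ for at most one value of $j$, which it knows. Let $F_v$ indicate that this happens to $v$ in at least $r$ sets. Then $\mathbb E[F_v]\le\binom{\mu}{r}M^{-r}\le2^{-r}\le1/(4n)$. Lemma~\ref{lem:derand} finds $f$ with $\sum_vF_v\le3/4$, so every $F_v$ is zero.

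\emph{Rounds.} A stage processes at most $\mu n/h$ sets, so $t,|C|\le1+L\mu n/h$. We process these sets simultaneously. Communication between neighbors slows down by a factor $O(\mu)$. The global sums form $O(\log n)$ batches of $O(\mu n/h)$ sums each. From these sums, and one more batch for the new sizes, all nodes learn what happened to each set and can renumber the sequence. A stage thus takes $\Ot(\Delta+n/h+D)$ rounds.
\end{proof}

\subsection{Finding a Balanced Cut or a Center}\label{sec:split}

The spread is a convex function of $\phi$, so maximizing it is not a convex program. We show that it is enough to maximize $O(\log n)$ linear functions. For this we use the following lemma, proved in Section~\ref{sec:pot}.

\begin{lemma}\label{lem:pot}
Suppose each $v\in U$ knows a number $b_v$, where $\sum_v|b_v|\le2$. Let $\mathrm{OPT}$ be the maximum of $\ip b\phi$ over all potentials on $U$. A potential with $\ip b\phi\ge\mathrm{OPT}-\eps_0$ can be computed in $\Ot(H)$ rounds of communication between neighbors in $G[U]$. Its values are rationals with a common $poly(n)$ denominator.
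\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
For a nonempty set $A\subseteq U$ define
\[e^+(A)=\max_\phi\,(\phi(A)-\phi(U)),\qquad e^-(A)=\max_\phi\,(\phi(U)-\phi(A)),\]
where $\phi$ ranges over potentials, and let $e(A)=e^+(A)+e^-(A)$. Start with $A=U$, for which $e(A)=0$.

For each of the $\beta$ ID bits in turn, partition $A$ into $A_0$ and $A_1$ by that bit. If one part is empty, go on to the next bit. Otherwise, for $i=0,1$ and both signs, apply Lemma~\ref{lem:pot} with $b=\pm(\mathbf 1_{A_i}/|A_i|-\mathbf 1_U/|U|)$. This gives four potentials $\phi_i^\pm$ with values
\[a_i^\pm:=\pm\big(\phi_i^\pm(A_i)-\phi_i^\pm(U)\big)\ge e^\pm(A_i)-\eps_0 .\]
The set sizes, values and spreads are computed exactly with $O(1)$ global sums. If one of the four potentials has spread at least $\eps_0$, return it. Otherwise replace $A$ by the part $A_i$ with the smaller value of $a_i^++a_i^-$.

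We claim that this replacement raises $e(A)$ by at most $6\eps_0$. The edge constraints on a potential are preserved by adding constants and by taking pointwise maxima and minima. Hence
\begin{align*}
\psi^+&=\max\{0,\ \phi_0^+-\phi_0^+(U),\ \phi_1^+-\phi_1^+(U)\},\\
\psi^-&=1+\min\{0,\ \phi_0^--\phi_0^-(U),\ \phi_1^--\phi_1^-(U)\}
\end{align*}
are potentials. All four spreads are below $\eps_0$, so $\psi^+(U)\le2\eps_0$ and $\psi^-(U)\ge1-2\eps_0$. On the other hand $\psi^+(A_i)\ge a_i^+$ and $\psi^-(A_i)\le1-a_i^-$ for both values of $i$. With $p_i=|A_i|/|A|$, these two potentials show that
\[e^+(A)\ge p_0a_0^++p_1a_1^+-2\eps_0,\qquad e^-(A)\ge p_0a_0^-+p_1a_1^--2\eps_0 .\]
Adding, the chosen part has $a_i^++a_i^-\le e(A)+4\eps_0$. So $e(A_i)\le e(A)+6\eps_0$, as claimed.

If no potential is returned, we end with $A=\{c\}$ and $e(A)\le6\beta\eps_0=1/2$. Let $d_U$ denote $\ell$-distance in $G[U]$. The potential $\min\{1,d_U(c,\cdot)/H\}$ shows that at most an $e^-(A)$ fraction of $U$ has $d_U(c,v)\ge H$. The potential $1-\min\{1,d_U(\cdot,c)/H\}$ shows that at most an $e^+(A)$ fraction has $d_U(v,c)\ge H$. The other vertices form a set $U^*$ as in (b). We find it by running Lemma~\ref{lem:pipe} from $c$ in $G[U]$ and in its reverse.
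\end{proof}

\subsection{Computing a Near-Optimal Potential}\label{sec:pot}

Lemma~\ref{lem:pot} asks for an approximate dual solution to a directed transshipment problem. The number of iterations must be nearly linear in $H$, which is what Sherman's regularizer~\cite{Sherman} provides. An iteration must also avoid global communication, so we keep the flow variables in a box and never normalize them.

\begin{proof}[Proof of Lemma~\ref{lem:pot}]
Ignore self-loops. An isolated vertex of $G[U]$ can choose its optimal value by itself, so assume there is none. Below, $e=(u,v)$ ranges over the edges of $G[U]$. Put
\[c_e=\min\{1,\ell(e)/H\}\ge1/H,\qquad\Gamma=12H/\eps_0,\qquad\xi=\eps_0/(8n^2).\]
Let $T=\Theta(\Gamma\log n/\eps_0)=\Ot(H)$ be an integer, with a large enough constant factor. Let $Z$ be the box of points $z=(x,y)$ with all $x_e\in[\xi,\Gamma]$ and all $y_v\in[0,1]$. Vertex $v$ stores $y_v$, and both endpoints of $e$ store $x_e$. Define
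\[\cL(x,y)=\ip by-\sum_e x_e(y_v-y_u-c_e),\qquad R(x,y)=\sum_e x_e\,(y_u^2+y_v^2+20\ln x_e).\]
Let $g=(\nabla_x\cL,-\nabla_y\cL)$ and $\cB_z(z')=R(z')-R(z)-\ip{\nabla R(z)}{z'-z}$.

\smallskip\emph{Step 1: two inequalities.} We show that for all $z,z',z''\in Z$,
\begin{equation}\label{eq:rel}
\cB_z(z')\ge0,\qquad \ip{g(z')-g(z)}{z'-z''}\le4\big(\cB_z(z')+\cB_{z'}(z'')\big).
\end{equation}
Fix an edge $e$. Let $X=\max\{x_e,x_e'\}$, $p=|x_e'-x_e|$ and $q_u=|y_u'-y_u|\le1$, and define $q_v$ likewise. The term $x_ey_u^2$ of $R$ contributes to $\cB_z(z')$ the amount
\[x_e'q_u^2+2y_u(x_e'-x_e)(y_u'-y_u)\ \ge\ Xq_u^2-3pq_u\ \ge\ \tfrac12Xq_u^2-\tfrac92\,p^2/X .\]
The term $20x_e\ln x_e$ has second derivative at least $20/X$ between $x_e$ and $x_e'$, so it contributes at least $10p^2/X$. The total contribution of $e$ is therefore at least
\begin{equation}\label{eq:edge}
p^2/X+\tfrac12X(q_u^2+q_v^2)\ \ge0 .
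\end{equation}

Define $X',p',q_u',q_v'$ in the same way for the pair $z',z''$. The edge contributes at most $p(q_u'+q_v')+p'(q_u+q_v)$ to the inner product in~\eqref{eq:rel}. We claim that
\[pq_u'\le2p^2/X+X'(q_u')^2 .\]
If $X\le2X'$, this follows from $pq_u'\le p^2/(2X)+X(q_u')^2/2$. Otherwise $X=x_e>2x_e'$, so $p>X/2$ and $pq_u'\le p\le2p^2/X$. The other three products are bounded symmetrically. Adding the four bounds and comparing with~\eqref{eq:edge} proves~\eqref{eq:rel}.

\smallskip\emph{Step 2: the proximal step.} Let $z\in Z$, and let $a$ be a vector with locally known, polynomially bounded entries. In $O(\log n)$ rounds we compute a point $\tilde z=\mathrm{Prox}(z,a)\in Z$ such that
\begin{equation}\label{eq:prox}
\ip a{\tilde z-z^*}\le\cB_z(z^*)-\cB_{\tilde z}(z^*)-\cB_z(\tilde z)+1/T\qquad\text{for all }z^*\in Z .
\end{equation}
Let $a'=a-\nabla R(z)$, which is also known locally. Expanding the definition of $\cB$ shows that~\eqref{eq:prox} is the same as $\ip{a'+\nabla R(\tilde z)}{\tilde z-z^*}\le1/T$. A minimizer of $\ip{a'}{\cdot}+R$ over $Z$ satisfies this with $0$ on the right. The vector $a'$, the diameter of $Z$, and the first and second derivatives of $R$ on $Z$ are all bounded by $poly(n)$. So it suffices to approximate a minimizer to within a small enough $1/poly(n)$.

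A minimizer is optimal in each coordinate, so it satisfies
\[\ln x_e=\Big[-1-\frac{a'_e+y_u^2+y_v^2}{20}\Big]_{\ln\xi}^{\ln\Gamma},\qquad y_v=\Big[\frac{-a'_v}{2\sum_{e\ni v}x_e}\Big]_0^1,\]
where the brackets denote truncation to the indicated interval. We apply these two rules alternately. One iteration only requires each $v$ to send $y_v$ to its neighbors.

If every $y_v$ changes by at most $\delta$, the first rule changes every $\ln x_e$ by at most $\delta/5$. Then $\ln\sum_{e\ni v}x_e$ changes by at most $\delta/5$. So does the output of the second rule: it is constant if $a'_v\ge0$, and otherwise $s\mapsto\min\{1,|a'_v|\exp(-s)/2\}$ is $1$-Lipschitz. Thus each iteration reduces the $\ell_\infty$ error in $y$ by a factor of five. It follows that $O(\log n)$ iterations on a fixed grid of $O(\log n)$-bit numbers reach the required accuracy.

\smallskip\emph{Step 3: the iteration.} Start from $z_0=(\xi\mathbf 1,\mathbf 0)$, and for $0\le t<T$ set
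\[z_t'=\mathrm{Prox}(z_t,g(z_t)/4),\qquad z_{t+1}=\mathrm{Prox}(z_t,g(z_t')/4).\]
This takes $O(T\log n)$ rounds. Apply~\eqref{eq:prox} to the first step with comparison point $z_{t+1}$, and to the second with an arbitrary $z^*=(x^*,y^*)$. Add one quarter of~\eqref{eq:rel} for $z_t,z_t',z_{t+1}$. The result is
\[\tfrac14\ip{g(z_t')}{z_t'-z^*}\le\cB_{z_t}(z^*)-\cB_{z_{t+1}}(z^*)+2/T .\]
Since $\cL$ is affine in each argument, $\ip{g(z)}{z-z^*}=\cL(x,y^*)-\cL(x^*,y)$. Summing over $t$, the average $(\bar x,\bar y)$ of the points $z_t'$ satisfies
\begin{equation}\label{eq:gap}
\cL(\bar x,y^*)-\cL(x^*,\bar y)\le4\,(\cB_{z_0}(z^*)+2)/T .
\end{equation}

\emph{Step 4: feasibility.} Let $\nu=\max\{0,\max_e(\bar y_v-\bar y_u-c_e)\}$. Take $y^*$ to be an optimal potential. Take $x_e^*=\xi$ on all edges, except that if $\nu>0$ we put $x_e^*=\Gamma$ on one edge attaining $\nu$. Then
\[\cB_{z_0}(z^*)\le2\xi n^2+2\Gamma+20\Gamma\ln(\Gamma/\xi)=O(\Gamma\log n),\]
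so by the choice of $T$ the right side of~\eqref{eq:gap} is at most $\eps_0/4$. Also $\cL(\bar x,y^*)\ge\mathrm{OPT}$ and $\cL(x^*,\bar y)\le\ip b{\bar y}-\Gamma\nu+2\xi n^2$. Hence
\[\ip b{\bar y}-\Gamma\nu\ge\mathrm{OPT}-\eps_0/2 .\]
As $\mathrm{OPT}\ge0$ and $\ip b{\bar y}\le2$, we get $\nu\le3/\Gamma\le\eps_0c_e/4$ for every edge. So $\phi=\bar y/(1+\eps_0/4)$ is a potential. The scaling changes the objective by at most $\eps_0/2$, and the values of $\phi$ have a common $poly(n)$ denominator.
\end{proof}

\section{A Faster Algorithm for Larger Diameters}\label{sec:large}

Step 3 of Algorithm~\ref{alg:main} pays $D$ rounds for each blocker vertex. As in~\cite{FN}, we reduce this cost by using a second skeleton inside the first.

\begin{proof}[Proof of Theorem~\ref{thm:sssp}(ii)]
By Lemma~\ref{lem:exact} it suffices to approximate distances from one source with $\eps=\Theta(1/\log n)$. Put
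\[D'=\max\{D,n^{2/5}\},\qquad N=\big\lceil\sqrt n/(D')^{1/4}\big\rceil,\qquad h'=\big\lceil N/\sqrt{D'}\big\rceil .\]
Then $n^{1/4}\le N=O(D')$ and $h'\le N$. Run Steps 1 and 2 of Algorithm~\ref{alg:main} with $h=\lceil n/N\rceil$. This takes $\Ot(n/N+D')$ rounds and gives $|Q|=\Ot(N)$. Repeat Step 2 from $Q$ in the reversed graph. The rounded distances are the same, so both endpoints of each edge of $G_Q$ now know its weight.

In place of Step 3, we approximate $\sigma$ by running Algorithm~\ref{alg:main} on $G_Q$ with hop bound $h'$. Starting with $\eps/3$ in place of $\eps$ absorbs the additional error. Our proofs use $n$ only as an upper bound on the number of vertices, and all weights and IDs are $poly(N)$, so they apply to $G_Q$.

We simulate this inner run in \emph{steps}. In a step the vertices of $Q$ broadcast some words to the whole network; a step with $m$ words costs $O(m+D)$ rounds. Steps 1 and 2 of the inner run communicate in three ways.
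\begin{enumerate}
\item There are $\Ot(h')$ rounds in which each vertex sends one word to all its neighbors, in Lemma~\ref{lem:pot} and to exchange set indices. Each round is one step with $\Ot(N)$ words.
\item There are $\Ot(1)$ batches of $\Ot(N/h')$ global sums. Each batch is one step with $\Ot(N^2/h')$ words, in which all summands are broadcast.
\item There are $\Ot(1)$ simultaneous applications of Lemma~\ref{lem:pipe}, counting the second passes in Algorithm~\ref{alg:halve}. Each has distance bound $\Ot(h')$, and each vertex handles $\Ot(N/h')$ sources. Here we do not pipeline: in step $i=0,1,\dots$ every vertex broadcasts all its entries of distance $i$. Since lengths are positive, the messages of tight predecessors have already arrived. This takes $\Ot(h')$ steps and $\Ot(N^2/h')$ words in total.
\end{enumerate}
Afterwards every node knows all estimates from Step 2 of the inner run. It can therefore finish the inner run, and then the outer Step 4, locally. The total number of rounds is
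\[\Ot\big(n/N+h'(N+D')+N^2/h'\big)=\Ot\big(\sqrt n\,(D')^{1/4}+D'\big)=\Ot\big(\sqrt n\,D^{1/4}+n^{3/5}+D\big).\qedhere\]
\end{proof}

\section{Conclusion}\label{sec:concl}

An approximate blocker set can be computed deterministically in about as many rounds as it takes to run hop-bounded searches from it. As a result, exact SSSP does not need randomization to run in sublinear rounds, or in near-optimal rounds when the diameter is polylogarithmic or at least $n^{2/3}$.

It remains open to match the randomized bound of~\cite{CF,RHMGZ} for intermediate diameters. Given Theorem~\ref{thm:blocker}, only the computation on the skeleton $G_Q$ needs to be improved. It is also open to extend our deterministic bounds to negative weights and to arbitrary real weights.

\end{document}
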